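\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\re}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\begin{document}
\title[Semi-flat Calabi-Yau metrics on $S^3$]{Singular Semi-Flat Calabi-Yau Metrics on $S^3$ and the ``Y'' Vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A \emph{semi-flat Calabi-Yau metric} is given in affine flat coordinates by the Hessian of a convex solution of $\det D^2\phi=1$. Gross-Wilson \cite{GW} and Kontsevich-Soibelman \cite{KS} conjectured that Calabi-Yau manifolds near a large complex structure limit collapse to such metrics, with singularities in codimension two. In dimension two, Loftin \cite{Lo} constructed many of them on $S^2$. They have parabolic holonomy around each singular point, and are asymptotic there to $|\log|w|^2|\,|dw|^2$.

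In dimension three the expected singular set is a trivalent graph, whose vertices are of two kinds, called positive and negative. For the quintic threefold the graph was described by Gross \cite{Gr} and Ruan \cite{Ru}. Finding the metric near a vertex is the ``Y'' vertex problem of Loftin-Yau-Zaslow \cite{LYZ}. We construct metrics on $S^3$ with exactly the expected singularities, and we determine their asymptotics.

\begin{thm}\label{global}
There are a graph $\Sigma\subset S^3$, an affine flat structure on $S^3\setminus\Sigma$ with linear holonomy in $\mathbf{SL}(3,\mathbb Z)$, and a semi-flat Calabi-Yau metric for this structure, such that $\Sigma$ is the Gross-Ruan graph of the quintic, with $250$ negative vertices, $50$ positive vertices and $450$ edges. Every singular point is described by Theorem \ref{vertex}.
\end{thm}

Near a negative vertex there are multivalued affine coordinates $(x_1,x_2,y)$. The holonomies around the three edges add to $y$, up to sign, the linear forms $x_1$, $x_2$ and $x_1-x_2$. The dual coordinate $s=\partial\phi/\partial y$ is single-valued. In the coordinates $(x_1,x_2,s)$, the graph $\Sigma$ is the corner locus of $\max(0,x_1,x_2)$ in the plane $s=0$, and the metric is
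\begin{equation}\label{split}
g=A+(\det A)\,ds^2,\qquad A=\textstyle\sum A_{ij}\,dx_i\,dx_j.
\end{equation}
A positive vertex is the Legendre transform of a negative one and carries the same metric. At $\Sigma$ we assume essentially only that the affine and dual affine coordinates are continuous. The precise notions, \emph{vertex model} and \emph{edge model}, are defined in Section \ref{models}. No symmetry or smallness is assumed.

\begin{thm}\label{vertex}
Let $r$ and $d$ be the Euclidean distances to the origin and to $\Sigma$ in the coordinates $(x_1,x_2,s)$.

\emph{(a)} For every vertex model, uniformly on the complement of $\Sigma$ as $r\to0$,
\begin{multline*}
A=(1+o(1))\left(\frac{3|\log r|}{4\pi}\right)^{2/3}\\
\times\left[dx_1^2-dx_1dx_2+dx_2^2+\frac23\left(\frac{\log d}{\log r}-1\right)m^2\right],
\end{multline*}
where $m\in\{dx_1,\,dx_2,\,dx_1-dx_2\}$ vanishes on the nearest edge.

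\emph{(b)} For every edge model, with $\Sigma=\{x_1=s=0\}$, there is $\mu>0$ such that, as $r\to0$,
$$g=(1+o(1))\left[\frac{|\log d|}{2\pi}\left(\mu^{-1/2}dx_1^2+\mu^{1/2}ds^2\right)+\mu\,dx_2^2\right].$$
Moreover, $\Sigma$ is a $C^1$ curve in the affine coordinates.
\end{thm}

The factor $1+o(1)$ means that the ratio of the two quadratic forms tends to $1$. Thus the singularity across an edge is the one in \cite{GW,Lo}. At a vertex there is no free parameter: the tangent cone is flat $\re^3$, and the edges meet in a plane at angles of $120^\circ$. Theorem \ref{general} below gives the exponents and limiting shapes in every dimension.

We recall earlier work. The metrics of \cite{LYZ} are built from affine spheres on the thrice-punctured sphere, and were not shown to have the required holonomy. Mooney \cite{Mo} found solutions with Y-shaped singularities and trivial holonomy. Zharkov \cite{Zh} formulated the local equation in the coordinates $(x,s)$. Li \cite{Li1} constructed Calabi-Yau metrics of Ooguri-Vafa type over the two vertices, and proposed a renormalization flow for their parameters. Our recursion (\ref{flow}) is a rigorous counterpart of that idea for the collapsed metric.

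On compact spaces, Li \cite{Li2,Li3}, with Blum-Liu \cite{BL}, proved convergence to a semi-flat metric over an open set of full measure. The optimal transport problem we use comes from Hultgren-Jonsson-Mazzon-McCleerey \cite{HJMM} and Andreasson-Hultgren \cite{AH}. The latter authors identified the singular set as a free boundary, in affine structures of the kind introduced by Haase-Zharkov \cite{HZ}. The solution on the boundary of a symmetric simplex is smooth off a set of codimension two \cite{AHJMM}. In dimension three it has vertices, whose holonomies are fifth powers of those above. Its asymptotics were found in dimension two in \cite{JMPS}. To our knowledge, neither the behavior of a metric at a vertex nor a compact example with the generic singularities was known.

Section \ref{models} sets up the local models. Section \ref{solve} constructs the metrics on spheres. In Section \ref{structure} we show that every blow-up is quadratic, and then follow the slow drift of the Hessian from one scale to the next. The blow-up uses the monotonicity formula of Collins-Tong \cite{CT}; see Collins-Firester-Tong \cite{CFT} for related work on transport between convex cones. Section \ref{mirror} treats the Legendre transform. Our compact examples are obtained for heights near the symmetric ones, and we do not address Gromov-Hausdorff convergence of the Ricci-flat metrics.

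Standard facts about the Monge-Amp\`ere equation are in \cite{Fi}. We use the smoothness of strictly convex Alexandrov solutions of $\det D^2\phi=1$, the interior estimates for them, and the J\"orgens-Calabi-Pogorelov theorem that entire convex solutions are quadratic.

\section{Local models}\label{models}

\subsection{Affine flat coordinates}\label{coords}

Let $\re_n$ be the dual of $\re^n$. Let $\Pi\subset\re_n$ and $\Pi^\vee\subset\re^n$ be convex polytopes, of dimensions $k$ and $l$, with $\la\Pi,\Pi^\vee\ra=0$. Put
\begin{gather*}
L(z)=\max_{m\in\Pi}\la m,z\ra,\qquad L^\vee(p)=\max_{v\in\Pi^\vee}\la p,v\ra,\\
c(z,p)=\la z,p\ra+L(z)L^\vee(p).
\end{gather*}
Let $Y$ and $Y^\vee$ be the corner loci of $L$ and $L^\vee$.

A \emph{model of type} $(\Pi,\Pi^\vee)$ consists of a volume-preserving homeomorphism $T\colon U\to U^\vee$ between neighborhoods of the origins, with $T0=0$, and continuous functions $\phi$ on $U$ and $\psi$ on $U^\vee$, vanishing at $0$, such that
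$$\Gamma(z,p):=\phi(z)+\psi(p)-c(z,p)\ge0,$$
with equality exactly when $p=Tz$. Its singular set is $\Sigma=Y\cap T^{-1}Y^\vee$. The definition is symmetric in $z$ and $p$, so each statement below has a dual. We use three operations on models.

\emph{Shearing.} For $v\in\Pi^\vee$, the map $\chi_v(z)=z+L(z)v$ is a homeomorphism preserving $L$ and volume, and
\begin{equation}\label{shear}
c(z,p)=\la\chi_vz,p\ra+L(\chi_vz)\bigl(L^\vee(p)-\la p,v\ra\bigr).
\end{equation}
In the coordinate $\chi_vz$ the model therefore has type $(\Pi,\Pi^\vee-v)$. We can translate $\Pi$ in the same way. From now on both polytopes contain the origin, so $L,L^\vee\ge0$. After shrinking $U^\vee$, extend $\phi$ to $\re^n$ as $\sup_p(c(\cdot,p)-\psi(p))$. By (\ref{shear}), $\phi$ is Lipschitz and convex in each coordinate $\chi_vz$. If $L^\vee(p)=\la p,v\ra$, then $\Gamma(\cdot,p)$ is convex in $\chi_vz$ too.

\emph{Recentering.} If $p_1=Tz_1$, then $\Gamma(z_1+z,p_1)$ and $\Gamma(z_1,p_1+p)$ are the potentials of a model. Its type is the pair of faces on which $z_1$ and $p_1$ attain their maxima.

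\emph{Rescaling.} For $r>0$ and $\Lambda\in\mathbf{SL}(n,\re)$, the functions $r^{-2}\phi(r\Lambda z)$ and $r^{-2}\psi(r\Lambda^{-t}p)$ give a model of type $(\Lambda^t\Pi,\Lambda^{-1}\Pi^\vee)$.

Off $Y$, the gradient of $c(\cdot,Tz)$ at $z$ is a continuous choice of subgradient of $\phi$. Hence
\begin{equation}\label{grad}
\nabla\phi(z)=Tz+L^\vee(Tz)\nabla L(z),\qquad L^\vee(\nabla\phi(z))=L^\vee(Tz).
\end{equation}
Locally this is $T$ followed by a shear, so it is injective and preserves volume. Thus $\phi$ is a smooth solution of $\det D^2\phi=1$ off $Y$. Where $Tz\notin Y^\vee$, put $v=\nabla L^\vee(Tz)$. In the coordinate $\chi_vz$ the gradient of $\phi$ is $T$, so $\phi$ is again a smooth solution. These charts differ by the linear maps $z\mapsto z+\la m,z\ra v$. They define an affine flat structure and a semi-flat Calabi-Yau metric $g$ on $U\setminus\Sigma$, which shearing and recentering do not change.

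\subsection{Vertices and edges}\label{three}

Let $n=3$, $z=(x_1,x_2,y)$ and $\Pi^\vee=[0,\partial_y]$. A \emph{vertex model} has $\Pi$ equal to the triangle with vertices $0,dx_1,dx_2$. An \emph{edge model} has $\Pi=[0,dx_1]$. Put $s=\la Tz,\partial_y\ra=\phi_y$. In any model,
\begin{multline}\label{mono}
\Gamma(z,Tz')+\Gamma(z',Tz)=\la z-z',Tz-Tz'\ra\\
+\bigl(L(z)-L(z')\bigr)\bigl(L^\vee(Tz)-L^\vee(Tz')\bigr).
\end{multline}
The right side vanishes if $z$ and $z'$ have the same $(x,s)$, and then $z=z'$. So $(x,s)$ is a topological chart, in which $\Sigma=\{x\in Y,\ s=0\}$. The forms $dx_i$ and the vector $\partial_y$ have the same expression in all the affine charts. Since $ds=g(\partial_y,\cdot)$ and $\det g=1$ in those charts, $g$ has the form (\ref{split}).

\begin{rem}
Models are solutions of Zharkov's equation with continuous first derivatives. Indeed, let $K(x,s)$ be continuous, and a smooth solution of $\det K_{xx}+K_{ss}=0$ for $s\ne0$. Suppose $K$ is strictly convex in $x$, and $\tilde K=K+L(x)\max(s,0)$ is strictly concave in $s$. Suppose $K_x$ and $\tilde K_s$ are continuous, and vanish at $0$ together with $K$. Then
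$$z=(x,-\tilde K_s),\quad Tz=(K_x,s),\quad \phi=\tilde K-s\tilde K_s,\quad \psi=\la x,K_x\ra-K$$
define a model. The inequality $\Gamma\ge0$ is the sum of the two partial Legendre inequalities.
\end{rem}

\subsection{Sections}

Call a convex set $S$ \emph{$C$-balanced} about $z_1$ if $z_1-S\subset C(S-z_1)$. Let $F$ be a convex body with $0$ in its interior and with polar $F^\circ$. By John's lemma, $|F||F^\circ|$ is bounded below in terms of the dimension, and an upper bound for it makes $F$ balanced about $0$. We need the same facts for the pairing $c$.

\begin{lem}\label{polar}
In the definitions of $c$ and $\chi_v$, allow $L$ to be any continuous function invariant under translation by $E=\spn\Pi^\vee$. Let $S$ be bounded and open, with $\chi_vS$ convex for $v=0$ and for each vertex $v$ of $\Pi^\vee$. For $z_1\in S$ put
$$S^*=\{p:\ c(z,p)-c(z_1,p)\le1\text{ for all }z\in S\}.$$
Then $|S||S^*|\ge c_n>0$. If $|S||S^*|\le C$, then $S$ is $C'$-balanced about $z_1$, where $C'=C'(C,n)$.
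\end{lem}

\begin{proof}
Translate so that $z_1=0$, and subtract $L(0)$ from $L$. Let $F=S\cap E$, and let $\bar S$ be the image of $S$ in $\re^n/E$. Neither changes when $S$ is replaced by $\chi_vS$.

Given $\sigma\in F^\circ\subset E^*$, choose a vertex $v$ maximizing $\sigma$. If $p|_E$ is a positive multiple of $\sigma$, then $c(z,p)=\la\chi_vz,p\ra$. The Hahn-Banach theorem for $\chi_vS$ extends $\sigma$ to some $p_\sigma\in S^*$, and then $\frac12(p_\sigma+\bar S^\circ)\subset S^*$. By Fubini's theorem $|S^*|\ge2^{-n}|F^\circ||\bar S^\circ|$. Similarly $\frac12(z+F)\subset S$ for $z\in S$, so $|S|\ge2^{-n}|F||\bar S|$. Therefore
$$|S||S^*|\ge4^{-n}\,|F||F^\circ|\cdot|\bar S||\bar S^\circ|.$$
This gives the lower bound. An upper bound makes $F$ and $\bar S$ both $C_1$-balanced. For $z\in S$ there is then $z'\in S$ with $f=(z+C_1z')/(1+C_1)\in F$. Hence $-z=C_1z'-(1+C_1)f\in C'S$.
\end{proof}

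The next argument is a form of Caffarelli's localization \cite{Ca1}.

\begin{prop}\label{sections}
For a given model and all small $h$, the set $S_h=\{\phi<h\}$ has volume comparable to $h^{n/2}$ and is balanced about every point of $S_{h/2}$. The constants are independent of $h$.
\end{prop}

\begin{proof}
The Monge-Amp\`ere measure of $\phi$ is at least Lebesgue measure, so $|S_h|\le Ch^{n/2}$. Let $z_1\in S_{h/2}$. Since $\phi$ is Lipschitz, each $\chi_vS_h$ contains a ball of radius $h/C$ about $\chi_vz_1$. So $hS_h^*$ is uniformly bounded, and $c_0hS_h^*\subset U^\vee$ for a fixed $c_0\in(0,\frac12)$.

For $p\in c_0hS_h^*$ we have $\Gamma(\cdot,p)>\Gamma(z_1,p)$ on $\partial S_h$. As $\Gamma(\cdot,p)$ is convex in one of the charts, its zeros lie in $S_h$. Preservation of volume now gives $(c_0h)^n|S_h^*|\le|S_h|$. Thus $|S_h||S_h^*|\le Ch^{-n}|S_h|^2\le C$, and Lemma \ref{polar} gives both claims.
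\end{proof}

\section{Solving the Monge-Amp\`ere equation}\label{solve}

\subsection{Strict convexity}

Let $\{m_i\}$ and $\{n_j\}$ be finite sets of primitive vectors in dual lattices of rank $n+1$, with $\la m_i,n_j\ra\le1$. Suppose that
$$P=\{\zeta:\la m_i,\zeta\ra\le\nu_i\},\qquad P^\vee=\{\xi:\la\xi,n_j\ra\le\nu_j^\vee\}$$
are bounded, where the \emph{heights} $\nu_i,\nu_j^\vee$ are positive. Let $I_\zeta$ and $J_\xi$ be the sets of indices for which equality holds at $\zeta$ and $\xi$. Give each facet the Lebesgue measure determined by its lattice. Dilate $P^\vee$ so that $\partial P$ and $\partial P^\vee$ have equal mass.

By Kantorovich duality \cite{Vi} there are functions on the boundaries satisfying
$$\Phi(\zeta)=\max_{\xi\in\partial P^\vee}\bigl(\la\zeta,\xi\ra-\Psi(\xi)\bigr),\qquad
\Psi(\xi)=\max_{\zeta\in\partial P}\bigl(\la\zeta,\xi\ra-\Phi(\zeta)\bigr),$$
and a coupling of the two measures supported on the zero set of $\Gamma=\Phi+\Psi-\la\cdot,\cdot\ra$. Call the zeros of $\Gamma$ \emph{contact pairs}. The following condition is a strict form of the stability of \cite{AH}:
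\begin{equation}\label{stable}
\la m_i,n_j\ra=1\quad\text{whenever }\Gamma(\zeta,\xi)=0,\ i\in I_\zeta,\ j\in J_\xi.
\end{equation}

\begin{prop}\label{homeo}
If (\ref{stable}) holds, the contact pairs form the graph of a volume-preserving homeomorphism $T\colon\partial P\to\partial P^\vee$. Near a contact pair $(\zeta,\xi)$ it is a model, whose type consists of translates of
$$\sigma_\zeta=\operatorname{conv}\{m_i:i\in I_\zeta\},\qquad\tau_\xi=\operatorname{conv}\{n_j:j\in J_\xi\}.$$
These models define a semi-flat Calabi-Yau metric, with integral linear holonomy, off the set $\Sigma$ where $\sigma_\zeta$ and $\tau_{T\zeta}$ both have positive dimension.
\end{prop}

\begin{proof}
The facets of $P$ with $\la m_i,n_j\ra=1$ are exactly those visible from the direction $n_j$. Projection along $n_j$ maps their union homeomorphically onto a convex polytope, and is unimodular on each facet. Call this \emph{chart $j$}. If $j\in J_\xi$, then $\la\xi'-\xi,n_j\ra\le0$ for all $\xi'\in P^\vee$. So $\la\cdot,\xi'-\xi\ra$ is convex in chart $j$, and hence so is $\Gamma(\cdot,\xi)$. By (\ref{stable}), all zeros of $\Gamma(\cdot,\xi)$ lie in this chart.

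If $\xi$ lies in an open facet and $\Psi$ is differentiable there, the gradient determines such a zero uniquely. Consequently the points in contact with a Borel set $S\subset\partial P$ form a set of measure $|S|$. Using the dual charts, we see that the Monge-Amp\`ere measure of $\Phi$ on each open facet is at least Lebesgue measure.

Fix a contact pair $(\zeta_0,\xi_0)$, and label the indices so that $0\in I_{\zeta_0}$ and $0\in J_{\xi_0}$. For $z\in m_0^\perp$ and $p\in n_0^\perp$ set
\begin{gather*}
\zeta=\zeta_0+z-L(z)n_0,\qquad\xi=\xi_0+p-L^\vee(p)m_0,\\
L(z)=\max_i\bigl(\la m_i,\zeta_0+z\ra-\nu_i\bigr),\qquad L^\vee(p)=\max_{j\in J_{\xi_0}}\la p,n_j-n_0\ra.
\end{gather*}
Here $i$ runs over the indices with $\la m_i,n_j\ra=1$ for all $j\in J_{\xi_0}$. Then $p$ is a coordinate on $\partial P^\vee$ near $\xi_0$. By (\ref{stable}), $z$ is a coordinate on $\partial P$ near the whole compact set $Z=\{\Gamma(\cdot,\xi_0)=0\}$. We have $\la\zeta-\zeta_0,\xi-\xi_0\ra=c(z,p)$, so
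\begin{equation}\label{local}
\Gamma(\zeta,\xi)=\Gamma(\zeta,\xi_0)+\Gamma(\zeta_0,\xi)-c(z,p).
\end{equation}
For $j\in J_{\xi_0}$, chart $j$ is $\chi_vz$ with $v=n_j-n_0$.

We have now checked everything used in the proof of Proposition \ref{sections}: convexity in the charts, the lower bound on the Monge-Amp\`ere measure, and the volume of contact sets. So the sets $\{\Gamma(\cdot,\xi_0)<h\}$ are uniformly balanced about $\zeta_0$. Their intersection $Z$ is thus balanced about each of its points. Taking an extreme point shows that $Z$ is a single point. With the dual statement and compactness, this gives the homeomorphism $T$.

Near $z=0$, $L$ is the support function of $\sigma_{\zeta_0}-m_0$, so (\ref{local}) exhibits a model. Its affine charts are the open facets of $P$, together with chart $j$ on the preimage of the $j$th open facet of $P^\vee$. In these charts its potential differs by an affine function from that of any overlapping model. So the local structures agree.
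\end{proof}

\subsection{Heights near the symmetric ones}

Let $\Delta$ be the Newton polytope of hypersurfaces of degree $n+2$ in $\mathbb{CP}^{n+1}$. Its vertices $m_0,\dots,m_{n+1}$ and the vertices $n_0,\dots,n_{n+1}$ of its polar satisfy $\la m_a,n_b\ra=1-(n+2)\delta_{ab}$. Let the $m_i$ be all the lattice points of $\partial\Delta$, and let $P^\vee$ be a dilate of $\Delta$.

\begin{prop}\label{near}
If all the heights $\nu_i$ are close enough to $1$, then (\ref{stable}) holds.
\end{prop}

\begin{proof}
We use probability measures and take $P^\vee=\Delta$. First let all $\nu_i=1$; here we follow the idea of \cite{AHJMM}. Write $\zeta=\sum\alpha_an_a$ and $\xi=\sum\beta_am_a$ in barycentric coordinates. If $\la m_i,\zeta\ra=1$ and $\la m_i,n_j\ra<1$, then $\alpha_j=0$. So we must exclude contact pairs with $\alpha_j=\beta_j=0$.

By averaging, take $\Phi$ and $\Psi$ invariant under permutations. Comparing a contact pair with its image under a transposition gives
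\begin{equation}\label{order}
(\alpha_a-\alpha_b)(\beta_a-\beta_b)\le0.
\end{equation}
So up to permutation each contact pair lies in the product of the simplices $\{\alpha_0\ge\dots\ge\alpha_{n+1}=0\}$ and $\{0=\beta_0\le\dots\le\beta_{n+1}\}$. The coupling transports one simplex to the other, and the pairing between them is nondegenerate. For transport between uniform measures on convex bodies, the potentials are strictly convex up to the boundary \cite{Ca2}. Hence each $\xi$ is in contact with only finitely many points.

Suppose $\alpha_j=\beta_j=0$. By (\ref{order}), $\alpha$ and $\beta$ have disjoint supports. Choose $a,b$ with $\beta_a>0$ and $\alpha_b>0$. The transposition of $j$ and $b$ fixes $\xi$ and moves $\zeta$ within the facet $\alpha_a=0$. By convexity a whole segment is in contact with $\xi$, a contradiction.

Proposition \ref{homeo} now applies. Any other optimal pair of potentials has the graph of $T$ in its contact set. It therefore has the same gradients almost everywhere, and the same $\Gamma$.

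Finally, suppose (\ref{stable}) fails along a sequence of heights tending to $1$, with $i$ and $j$ fixed. The measures on $\partial P$ converge, since up to the factors $\nu_i$ they are radial projections of the volume of $P$. The potentials are uniformly Lipschitz. So a subsequence of the potentials and couplings converges to a solution of the symmetric problem. The offending contact pairs converge to one with $\alpha_j=\beta_j=0$, which is impossible.
\end{proof}

\subsection{The singular graph}

Let $n=3$, and triangulate each of the ten $2$-faces of $\Delta$ into $25$ unimodular triangles. The \emph{Gross-Ruan graph} has a negative vertex for each triangle, and a positive vertex for each of the $50$ unit segments in the edges of $\Delta$. It has an edge for each pair consisting of a $2$-face and a segment of its triangulation. This edge joins the two triangles adjacent to the segment in that face. If there is only one such triangle, it joins that triangle to the positive vertex. The graph is connected.

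\begin{proof}[Proof of Theorem \ref{global}]
Take $\nu_i=1+tf(m_i)$ with $t>0$ small, where $f$ induces such triangulations. A positive quadratic form invariant under permutations will do. Propositions \ref{homeo} and \ref{near} give a metric on $\partial P\setminus\Sigma$, and $\partial P\cong S^3$. It remains to identify $\Sigma$.

Label $\zeta\in\Sigma$ by $(\sigma,\tau)=(\sigma_\zeta,\tau_{T\zeta})$. By (\ref{stable}), $\sigma$ lies in the face of $\Delta$ dual to $\tau$, and it is a cell of the triangulation. The possible dimensions are $(2,1)$, $(1,2)$ and $(1,1)$. These labels are the negative vertices, positive vertices and edges of the Gross-Ruan graph. Both simplices are unimodular. So in a lattice basis we have, respectively, a vertex model, the dual of a vertex model, and an edge model. Thus $\Sigma$ is a compact graph, and each of its vertices meets one half-edge with each of the three adjacent labels.

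Suppose $\zeta$ and $\zeta'$ have the same label, and $\zeta-\zeta'$ is parallel to $\tau$. Then $\la\zeta-\zeta',T\zeta-T\zeta'\ra=0$, so $\Gamma(\zeta,T\zeta')=0$ and $\zeta=\zeta'$. For a vertex label, $\zeta-\zeta'$ is automatically parallel to $\tau$, by counting dimensions. So each vertex label occurs at most once. For an edge label, the class of $\zeta$ modulo the direction of $\tau$ is an injective real coordinate. So there are no circles, and each arc joins the two vertices its label prescribes.

Hence $\Sigma$ is a union of components of the Gross-Ruan graph. It is not empty, because $S^3$ has no affine flat structure. So it is the whole graph.
\end{proof}

\section{Structure of the singularities}\label{structure}

In this section $k,l\ge1$. Identify $\re_n$ with $\re^n$ by the Euclidean metric, and let $\E$ denote integration against the standard Gaussian measure. Put
$$\omega=\E[L],\qquad\Theta=\omega^{-1}\E[D^2L],\qquad\ep=\omega\omega^\vee,$$
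where $\omega^\vee$ and $\Theta^\vee$ are defined from $L^\vee$. The Gaussian mean width $\omega$ is comparable to the diameter of $\Pi$, and so to the Lipschitz constant of $L$. The matrix $\Theta$ is positive semidefinite, has trace $1$, and is supported on $\spn\Pi$. The number $\ep$ measures the size of the holonomy. By (\ref{grad}),
\begin{equation}\label{close}
|\nabla\phi(z)-Tz|\le C\ep|\nabla\phi(z)|.
\end{equation}

\subsection{Blow-up analysis}

\begin{prop}\label{blowup}
Every model has a sequence of rescalings for which $\ep\to0$, and $\phi\to\frac12|z|^2$ and $\psi\to\frac12|p|^2$ locally uniformly.
\end{prop}

\begin{proof}
Shears differ from the identity by $O(\ep)$. We may therefore assume that both polytopes have their barycenters at $0$.

\emph{Compactness.} By Proposition \ref{sections} we can rescale with $r=\sqrt h$ so that $\{\phi<1\}$ lies between two fixed balls centered at $0$. The set $\{\psi<1\}$ lies in twice the polar of this set. It is balanced and has volume bounded below, so it too lies between two fixed balls. Since $c\le2$ on the product of these sets, $\ep$ is bounded.

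Proposition \ref{sections} also gives $S_{t/2}\subset\theta S_t$ for a fixed $\theta<1$. So as $h\to0$ the rescaled potentials are uniformly Lipschitz on each ball, and their sublevel sets shrink to $0$ uniformly as the level tends to $0$. By (\ref{close}), $T$ and $T^{-1}$ are uniformly bounded on each ball.

\emph{Monotonicity.} For the original model put
$$\rho=\phi+\psi\circ T=\la z,\nabla\phi\ra,\qquad u=\phi-\psi\circ T.$$
Let $\mathcal R$ and $\mathcal R^\vee$ be the Euler vector fields in $z$ and in $p=Tz$. At almost every point $\nabla\phi$ is a linear function of $p$, and with $g=D^2\phi$ we have
$$\mathcal R\rho=\rho+g(z,z),\quad\mathcal R^\vee\rho=\rho+g^{-1}(\nabla\phi,\nabla\phi),\quad du=\nabla\phi-g(z,\cdot).$$
Hence $\mathcal R\rho+\mathcal R^\vee\rho=4\rho+|du|_g^2$. Almost every ray in $z$ misses $Y$, and almost every ray in $p$ misses $Y^\vee$. Along these rays $\rho$ is smooth and increasing. Let $I(h)=\int(h-\rho)_+^2$. Integration by parts in the two systems of polar coordinates gives
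$$\int(h-\rho)_+\bigl(4\rho+|du|_g^2\bigr)=nI(h).$$
Since $hI'=2I+2\int(h-\rho)_+\rho$, this says
$$-2h\frac{d}{dh}\bigl(h^{-2-n/2}I\bigr)=h^{-2-n/2}\int(h-\rho)_+|du|_g^2.$$
Now $I(h)\le h^2|S_h|\le Ch^{2+n/2}$. So the right side tends to $0$ along some sequence $h\to0$. For the corresponding rescalings, $\int(1-\rho)_+|du|_g^2\to0$.

We have $|\mathcal Ru|\le|du|_g\,g(z,z)^{1/2}$, and $g(z,z)$ is bounded in $L^1_{\rm loc}$ by convexity. So $\mathcal Ru\to0$ in $L^1$ on the star-shaped set $\{\rho<\frac12\}$. Also $|u|\le\rho\le C|z|$. Integrating along rays, we find that $u\to0$ in $L^1$ on this set.

\emph{The holonomy disappears.} Let $\pi$ be the orthogonal projection onto $\spn\Pi^\vee$. By (\ref{grad}) and its dual, for $p=Tz$,
$$\la\pi p,\nabla\psi\ra-\la\pi z,\nabla\phi\ra=L(z)L^\vee(p).$$
Fix $t>0$ so small that $\rho<\frac12$ wherever $\phi<t$ or $\psi\circ T<t$. Integration by parts gives
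$$2\int(t-\phi)_+\la\pi z,\nabla\phi\ra\,dz=l\int(t-\phi)_+^2\,dz,$$
and likewise for $\psi$. Subtract the two identities. Since $u\to0$ and $T$ preserves volume,
$$\int(t-\psi)_+\,L(T^{-1}p)\,L^\vee(p)\,dp\to0.$$
The barycenter condition gives $L(z)\ge|\la m,z\ra|/n$ for all $m\in\Pi$. So $L\ge\eta\omega$ outside a slab of width $C\eta$, and similarly for $L^\vee$. For a small fixed $\eta$, the two slabs remove less than half the measure of $\{\psi<t/2\}$. The last integral is therefore at least $\ep/C$, and $\ep\to0$.

Pass to a locally uniform limit $\phi_\infty$. By (\ref{close}), $\nabla\phi_\infty$ pushes Lebesgue measure on $\re^n$ to itself. So $\phi_\infty$ is an entire Alexandrov solution of $\det D^2\phi_\infty=1$, and is quadratic. The limit of $\psi$ is its Legendre transform. A unimodular linear change completes the proof.
\end{proof}

\subsection{Linearization}

In this subsection and the next, constants depend only on $n$. Call a model \emph{$\delta$-flat} if $\ep\le\delta$, if $U$ and $U^\vee$ contain the ball $B_5$, and if
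$$|\psi-q|\le\delta,\qquad|\phi-q^*|\le\delta\qquad\text{on }B_5$$
for some pair $q(p)=\frac12|p|^2+\la b,p\ra+b_0$ and $q^*(z)=\frac12|z-b|^2-b_0$.

In Appendix \ref{app} we construct a function $V$, with Lipschitz constant $C\ep$ on $B_5$, such that
\begin{equation}\label{V}
\begin{gathered}
\Delta V=L\,\Delta L^\vee,\qquad\lambda^{-2}V(\lambda p)=V(p)+\tfrac12H(p,p)\log\lambda,\\
H=\ep(\Theta-\Theta^\vee).
\end{gathered}
\end{equation}
Here $\Delta$ is the Laplacian. Since $L$ and $L^\vee$ depend on orthogonal variables, $V^\vee=LL^\vee-V$ satisfies $\Delta V^\vee=L^\vee\Delta L$.

The following harmonic approximation is in the spirit of \cite{GO,Sa}. Its proof rests on the fact that $\phi-q^*$ and $\psi-q$ are both subharmonic and nearly cancel.

\begin{lem}\label{approx}
Let a model be $\delta$-flat with $\delta$ small. There is a harmonic function $f$ on $B_{3/2}$, with $|f|\le C\delta$, such that on $B_{3/2}$
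$$|\psi-q-V-f|\le C\delta^{7/4},\qquad|\nabla(\psi-q)|+|Tz-z|\le C\delta^{3/4}.$$
\end{lem}

\begin{proof}
By convexity, $\phi-q^*$ and $\psi-q$ have gradients at most $C\eta$ on $B_4$, where $\eta=\delta^{1/2}$. By (\ref{close}) and $T0=0$, the quantities $|b|$, $|Tz-z|$ and $|T^{-1}p-p|$ are also at most $C\eta$.

Off $Y$ we have $\Delta\phi\ge n$, since $\det D^2\phi=1$. Across a wall of $Y$, the jump of $\nabla\phi$ is $L^\vee(Tz)$ times that of $\nabla L$. As $\phi$ is convex, we get $\Delta\phi\ge n+L^\vee(Tz)\Delta L$ as measures. The dual inequality holds for $\psi$. Hence
$$u_1=\phi-q^*-V^\vee+C\eta\,\omega^\vee L,\qquad u_2=\psi-q-V+C\eta\,\omega L^\vee$$
are subharmonic. Since $q^*(p+b)+q(p)=\la p+b,p\ra$,
\begin{equation}\label{sum}
u_1(p+b)+u_2(p)=\Gamma(p+b,p)+O(\delta\eta).
\end{equation}
By (\ref{mono}), $0\le\Gamma(z,p)\le2|z-T^{-1}p|\,|Tz-p|$. For $z=p+b$ the two factors are $|\nabla(\psi-q)(p)|+O(\delta)$ and $|\nabla(\phi-q^*)(z)|+O(\delta)$. Caccioppoli's inequality for bounded subharmonic functions bounds each by $C\delta$ in $L^2(B_3)$.

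So the subharmonic function (\ref{sum}) is at least $-C\delta\eta$, and has $L^1$ norm at most $C\delta\eta$. It is therefore $O(\delta\eta)$ on $\bar B_{5/2}$. Let $f_1$ and $f$ be the harmonic functions on this ball with the boundary values of $u_1(\cdot+b)$ and $u_2$. Then $f_1+f=O(\delta\eta)$, and
$$f\ge u_2\ge-u_1(\cdot+b)-C\delta\eta\ge-f_1-C\delta\eta\ge f-C\delta\eta.$$
Thus $u_2=f+O(\delta\eta)$, and likewise $u_1(\cdot+b)=f_1+O(\delta\eta)$.

On $B_{9/4}$, each of $\phi-q^*$ and $\psi-q$ is now within $C\delta^{3/2}$ of a $C\delta$-Lipschitz function. Convexity and difference quotients of step $\delta^{3/4}$ bound their gradients by $C\delta^{3/4}$ on $B_2$. Repeat the argument inside $B_2$ with $\eta=\delta^{3/4}$.
\end{proof}

\subsection{The drift of the Hessian}

For a continuous function $w$, let $\mathcal Mw$ be the trace-free symmetric matrix $X$ such that $\frac12X(p,p)$ is the component of $w|_{\partial B_1}$ in the spherical harmonics of degree two. Given a $\delta$-flat model and a small $\lambda>0$, put
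$$X=\mathcal M\bigl(\lambda^{-2}\psi(\lambda\,\cdot)\bigr),\qquad\tilde\psi(p)=\lambda^{-2}\psi(\lambda e^{-X/2}p),$$
and rescale $\phi$ accordingly. Write $\kappa=-\log\lambda$.

\begin{lem}\label{step}
One can fix $\lambda$ so that, for small $\delta$, the new model is $(\frac12\delta+C\ep)$-flat, and
$$|X|\le C\delta,\qquad X=\mathcal M\psi-\kappa H+O(\delta^{7/4}),\qquad\mathcal M\tilde\psi=O(\delta^{7/4}).$$
\end{lem}

\begin{proof}
The operator $\mathcal M$ kills $|p|^2$ and affine functions, and $\mathcal M(\lambda^{-2}f(\lambda\,\cdot))=D^2f(0)$ for every $\lambda\le1$. So Lemma \ref{approx} and (\ref{V}) give the two statements about $X$. Composing with $e^{-X/2}$ changes $\frac12|p|^2$ by $-\frac12X(p,p)+O(\delta^2)$. It changes the rescaled $\psi-q$ by $O(\delta^{7/4})$, by the gradient bound. This gives the estimate for $\mathcal M\tilde\psi$.

Let $\hat q$ be $\frac12e^X(p,p)$ plus the affine Taylor polynomial of $q+f$ at $0$. Since $|X-D^2f(0)|\le C_\lambda(\ep+\delta^{7/4})$,
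$$|\psi-\hat q|\le C\lambda^3\delta+C_\lambda(\ep+\delta^{7/4})\quad\text{on }B_{7\lambda}.$$
For $z\in B_{6\lambda}$, the value $\phi(z)$ is the maximum of $c(z,\cdot)-\psi$ on $B_{7\lambda}$, because $Tz$ lies in that ball. So $\phi$ satisfies the same estimate with the Legendre transform of $\hat q$. Divide by $\lambda^2$, fix $\lambda$ with $C\lambda\le\frac14$, and take $\delta$ small. The new $\ep$ is at most twice the old one.
\end{proof}

We now iterate, starting from a $\delta_0$-flat model. The $j$th model is a rescaling at a scale $r_j=r_0\lambda^j$. Its coordinates are orthonormal for a quadratic form $Q_j$ of determinant $1$ on the original space. Let $\ep_j,\omega_j,\Theta_j,\dots$ be its data, and put
$$\delta_{j+1}=\tfrac12\delta_j+C\ep_j,\qquad e_j=2^{-j}\delta_0+\ep_j^{7/4}.$$

\begin{prop}\label{iterate}
If $\delta_0$ is small, the iteration continues forever, with
$$\ep_j\le\frac{C}{j+\ep_0^{-1}},\qquad\delta_j\le2^{-j}\delta_0+C\ep_j,\qquad\sum_je_j\le C\delta_0^{3/4}.$$
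Moreover $e_j=o(\ep_j)$, and in the coordinates of the $j$th model
\begin{equation}\label{flow}
Q_{j+1}=\mathrm{Id}+\kappa\ep_j(\Theta_j-\Theta_j^\vee)+O(e_j).
\end{equation}
\end{prop}

\begin{proof}
As long as $\delta_j$ stays small, $\ep_{j+1}\ge0.9\,\ep_j$. This gives the bound on $\delta_j$. Since $Q_{j+1}=e^{-X_j}$ in the $j$th coordinates, Lemma \ref{step} gives (\ref{flow}).

The function $\Lambda\mapsto\omega(\Lambda\Pi)$ is smooth near the identity, with derivatives bounded by $C\omega$, as one sees by differentiating the Gaussian density. Its differential at the identity is $X\mapsto\omega\tr(X\Theta)$. The polytopes are multiplied by $e^{X_j/2}$ and $e^{-X_j/2}$. So, with $|\Theta|^2=\tr\Theta^2$,
\begin{equation}\label{width}
\log\frac{\omega_{j+1}}{\omega_j}=-\frac\kappa2\ep_j|\Theta_j|^2+O(e_j),
\end{equation}
and dually. As $|\Theta_j|^2\ge1/n$, we get $\log(\ep_{j+1}/\ep_j)\le-\ep_j/C+C2^{-j}\delta_0$. This yields the bound on $\ep_j$, so $\delta_j\le C\delta_0$ and the induction closes. The bound on $\sum e_j$ follows. Finally $e_j=o(\ep_j)$, because $\ep_j\to0$ and $\ep_j\ge0.9^j\ep_0$.
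\end{proof}

Among inner products on $\spn\Pi$, the ratio $R=\omega(\Pi)/\operatorname{vol}_k(\Pi)^{1/k}$ is proper modulo scaling. Its critical points are those with $\Theta=\mathrm{Id}/k$. At such a point, let $\Lambda$ be positive definite with determinant $1$. Convexity in $\Lambda$ gives $\omega(\Lambda\Pi)\ge\omega\tr\Lambda/k$, which exceeds $\omega$ unless $\Lambda=\mathrm{Id}$. So up to scale there is one critical point $G_\Pi$, and it is the minimum. This is the minimal mean width position of Giannopoulos-Milman \cite{GM}. It makes a simplex regular.

\begin{thm}\label{general}
For any model with $k,l\ge1$ there are quadratic forms $Q_r$ of determinant $1$ such that $\phi=\frac12Q_r+o(r^2)$ on $\{Q_r\le r^2\}$, and, as $r\to0$,
\begin{gather*}
|\log r|^{\frac{2l}{k+l}}\,Q_r^{-1}\big|_{\spn\Pi}\to C_1G_\Pi,\\
|\log r|^{\frac{2k}{k+l}}\,Q_r\big|_{\spn\Pi^\vee}\to C_2G_{\Pi^\vee},
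\end{gather*}
with $C_1,C_2>0$. The size of the holonomy with respect to $Q_r$ satisfies
\begin{equation}\label{eps}
\ep\sim\frac{2kl}{(k+l)|\log r|}.
\end{equation}
If $k+l=n$, the limits depend only on the type of the model.
\end{thm}

\begin{proof}
Proposition \ref{blowup} starts the iteration. Put $Q_r=Q_j$ for $r_{j+1}<r\le r_j$. The statement about $\phi$ holds because $\delta_j\to0$. Let $v_j$ and $v_j^\vee$ be the volumes of the two polytopes in the $j$th model. By (\ref{flow}), both $\log(v_{j+1}/v_j)$ and $\log(v^\vee_{j+1}/v^\vee_j)$ equal $-\frac\kappa2\ep_j+O(e_j)$. So $v_j/v_j^\vee$ has a positive limit. With (\ref{width}) we also get
\begin{align*}
\log(R_{j+1}/R_j)&=-\tfrac\kappa2\ep_j\,|\Theta_j-\mathrm{Id}/k|^2+O(e_j),\\
\ep_{j+1}^{-1}-\ep_j^{-1}&=\tfrac\kappa2\bigl(|\Theta_j|^2+|\Theta_j^\vee|^2\bigr)+o(1).
\end{align*}
The second line shows that $\sum\ep_j=\infty$. Since $R$ is bounded below, the first shows that $R_j$ converges, and that $\Theta_j-\mathrm{Id}/k\to0$ along a subsequence. So $R_j$ tends to the minimum of $R$, and the inner products converge to $G_\Pi$ modulo scaling. The same holds for $\Pi^\vee$.

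Now $|\Theta_j|^2\to1/k$ and $|\Theta_j^\vee|^2\to1/l$, and the second line gives (\ref{eps}). Hence $v_j^{1/k}(v_j^\vee)^{1/l}|\log r_j|$ has a positive limit depending only on the type. Together with the limit of $v_j/v_j^\vee$, this gives the stated powers. If $k+l=n$, the ratio $v_j/v_j^\vee$ is determined by the type, because $\det Q_j=1$.
\end{proof}

\subsection{Fine structure}

We return to the models of Subsection \ref{three}. Let $A_j$ be the form which $Q_j$ induces on the $x$-plane $\re^3/\re\partial_y$, and put $g_j=A_j+(\det A_j)\,ds^2$. Note that $Q_j(\partial_y,\partial_y)=1/\det A_j$.

\begin{lem}\label{point}
Consider any sequence of steps of such iterations with $\delta_j\to0$. Take points $(x,s)$ of $g_j$-length at most $r_j$, whose $g_j$-distance from $\Sigma$ is at least $r_j/C$. Then $g=(1+o(1))g_j$ at these points.
\end{lem}

\begin{proof}
In the $j$th model $Tz=z+o(1)$. So $(x,s)/r_j$, measured by $g_j$, agrees with $z$ up to an isometry and an error $o(1)$. Hence either $z$ stays away from $Y$, or $Tz$ stays away from $Y^\vee$. Accordingly $\phi$ or $\psi$ is a smooth solution on a ball of fixed size, converging uniformly to the standard quadratic. By the interior estimates its Hessian tends to the identity. So $g$ tends to the identity in one of the affine charts, and $dx_i$ and $\partial_y$ are the same in all of them.
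\end{proof}

\begin{proof}[Proof of Theorem \ref{vertex}]
\emph{Iteration along an edge.} Let $\Pi$ be a translate of $[0,m]$, and let $\mathbf e$ be a primitive vector of the $x$-plane with $m(\mathbf e)=0$. Put $\mu_i=A_i(\mathbf e,\mathbf e)$, so that $\mu_i=|m|^2\det A_i$ with $|m|$ measured by $A_i$. A segment of length $\ell$ has $\omega=\ell/\sqrt{2\pi}$. Hence $\ep_i\Theta_i=m^2/(2\pi\sqrt{\mu_i})$, and (\ref{flow}) becomes
$$A_{i+1}=(1+O(e_i))\left(A_i+\frac{\kappa\,m^2}{2\pi\sqrt{\mu_i}}\right).$$
Evaluating on $\mathbf e$ shows that $\mu_i$ converges and that $\mu_i=(1+O(\delta_0^{3/4}))\mu_0$. Therefore, uniformly in $i$,
\begin{equation}\label{edge}
A_i=\bigl(1+O(\delta_0^{3/4})\bigr)\left(A_0+\frac{i\kappa\,m^2}{2\pi\sqrt{\mu_0}}\right).
\end{equation}

Suppose a point $(x,s)\ne0$ has $g_0$-length at most $r_0$, and $x$ is $A_0$-orthogonal to $\mathbf e$. Let $i$ be the last index for which its $g_i$-length is at most $r_i$. By (\ref{edge}) it is almost $g_i$-orthogonal to the edge. So Lemma \ref{point} applies. The value of $A$ at the point is then given by (\ref{edge}), up to a factor that tends to $1$ with $\delta_0$. Any point close to the edge is brought to this position by recentering at its $g_0$-orthogonal projection on the edge. After a fixed dilation, recentering and shearing keep the flatness as small as we wish when $\delta_0$ is small.

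\emph{Part} (b). Start the iteration at an arbitrarily late step, so that $\delta_0$ is arbitrarily small. As the point tends to the origin, $i\kappa\sim|\log d|$. So (\ref{edge}) gives the formula, with $\mu=\lim\mu_i$.

The curve $\Sigma$ is a graph over $x_2$ in the affine plane $x_1=0$. On this plane write
$$Q_i=\mu_i\,dx_2^2+(\det A_i)^{-1}(dy-t_i\,dx_2)^2.$$
The main term of (\ref{flow}) is diagonal in this decomposition, and $\det A_i\le Ci$. So $|t_{i+1}-t_i|\le Ci^{1/2}e_i\le Ci^{-5/4}$, and $t_i$ converges with error $O(i^{-1/4})$. A point of $\Sigma$ at scale $r_i$ has $Tz\in Y^\vee$. By Lemma \ref{approx} it satisfies $|y/x_2-t_i|\le Ci^{1/2}\delta_i^{3/4}\le Ci^{-1/4}$. Thus the difference quotients of the graph converge, at a rate which is uniform for nearby centers. Hence $\Sigma$ is $C^1$.

\emph{Part} (a). By Theorem \ref{general} the triangle becomes equilateral, so
$$A_j=(1+o(1))\,a_j\,(dx_1^2-dx_1dx_2+dx_2^2)$$
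for some numbers $a_j$. Asymptotically its sides have length $2/\sqrt{3a_j}$, and $\partial_y$ has length $2/(\sqrt3\,a_j)$. For a polygon, $\sqrt{2\pi}\,\omega$ is half the perimeter. So $\ep_j\sim\pi^{-1}a_j^{-3/2}$. Comparison with (\ref{eps}) gives
\begin{equation}\label{aj}
a_j^{3/2}\sim\frac{3j\kappa}{4\pi}.
\end{equation}

It suffices to verify the formula along a subsequence of any sequence of points tending to the vertex. For each point let $j$ be the last index for which its $g_j$-length is at most $r_j$. Then $|\log r|=j\kappa+O(\log j)$.

If the $g_j$-distance to $\Sigma$ is at least $r_j/C$, then $\log d/\log r\to1$. Lemma \ref{point} and (\ref{aj}) give the result.

Otherwise we may assume this distance is $o(r_j)$. Recenter the $j$th model at the $g_j$-nearest point of $\Sigma$, and dilate by a fixed factor to exclude the other walls. This gives an edge iteration with initial form $A_j$ and with flatness tending to $0$. By (\ref{edge}),
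$$A=(1+o(1))\left(A_j+\frac{i\kappa\,m^2}{2\pi\sqrt{a_j}}\right),\qquad|\log d|=(i+j)\kappa+O(\log(i+j)).$$
By (\ref{aj}) the coefficient of $m^2$ is $(1+o(1))\frac23a_j\,i/j$. Finally $1+i/j\sim\log d/\log r$, which gives the stated formula.
\end{proof}

\begin{rem}
At scale $r_j$, the metric in (a) is at least $(1-o(1))g_j$. It is at most $(1+o(1))(1+C|\log\hat d|/j)^2g_j$, where $r_j\hat d$ is the $g_j$-distance to $\Sigma$. Integrating along segments transverse to $\Sigma$ shows that the tangent cone at the vertex is flat $\re^3$, as stated in the introduction.
\end{rem}

\section{Mirror symmetry}\label{mirror}

Exchanging $(\phi,\Pi)$ with $(\psi,\Pi^\vee)$ is the Legendre transform in each affine chart. So in Theorem \ref{global}, $T$ is an isometry onto a second semi-flat Calabi-Yau metric, on $\partial P^\vee\setminus T\Sigma$, with the dual affine structure. It has $250$ positive and $50$ negative vertices, as expected for the mirror quintic.

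The two kinds of vertex have the same metric asymptotics, but their torus fibers differ. The fiber is the tangent space modulo its lattice. At a negative vertex the holonomy fixes the circle generated by $\partial_y$. At a positive vertex it fixes a $2$-torus, with flat metric $A^{-1}$. Theorem \ref{vertex} gives the following at once.

\begin{prop}
Approach a vertex so that $\log d/\log r\to1$. The length of the invariant circle at a negative vertex, and the area of the invariant $2$-torus at a positive vertex, are both asymptotic to
$$\frac2{\sqrt3}\left(\frac{4\pi}{3|\log r|}\right)^{2/3}.$$
The conformal structure of the $2$-torus converges to the hexagonal one.
\end{prop}

\appendix
\section{The logarithmic term}\label{app}

We construct the function $V$ of (\ref{V}). The measure $F=L\Delta L^\vee$ is homogeneous of degree $0$, so it is given by a measure $F_0$ on the unit sphere. By convexity, $\Delta L^\vee$ has mass at most $C\omega^\vee t^{n-1}$ on balls of radius $t$. Hence $F_0$ has mass at most $C\ep t^{n-2}$ on balls of radius $t$ in the sphere.

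Write the degree two component of $F_0$ as $\frac{n+2}2H(\theta,\theta)$, with $H$ trace-free. Then
$$(\Delta_{S^{n-1}}+2n)V_0=F_0-\tfrac{n+2}2H(\theta,\theta)$$
is solvable. By the mass bound, the Green's function gives a continuous solution with $|V_0|\le C\ep$. Put
$$V(p)=|p|^2V_0(p/|p|)+\tfrac12H(p,p)\log|p|.$$
Then $\Delta V=F$, and $V$ scales as in (\ref{V}).

For the Lipschitz bound, fix $p_0\in B_5\setminus Y^\vee$. The Laplacian of $V-L(p_0)L^\vee$ has total variation at most $C\ep t^n$ on $B_t(p_0)$. So the integral of $|p-p_0|^{1-n}$ against it over $B_1(p_0)$ is $O(\ep)$. This gives $|\nabla V(p_0)|\le C\ep$.

It remains to compute $H$. The average of $H(\theta,\theta)\,\theta\otimes\theta$ over the sphere is $2H/(n(n+2))$, and $\E|p|^2=n$. Hence
$$H=\E\bigl[F\,(p\otimes p-\mathrm{Id})\bigr]=\E[D^2F].$$
If a distribution $w$ is homogeneous of degree $a$, then $\E[\Delta w]=\E\la p,\nabla w\ra=a\,\E[w]$. Thus
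$$\E[\Delta L^\vee]=\omega^\vee,\qquad\E[\Delta\nabla L^\vee]=0,\qquad\E[\Delta D^2L^\vee]=-\omega^\vee\Theta^\vee.$$
Since $L$ and $L^\vee$ depend on independent Gaussian variables, the product rule gives $H=\omega\omega^\vee(\Theta-\Theta^\vee)$.

\end{document}
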